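\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Reg}{\mathrm{Reg}}

\title{Finiteness of ribbon predecessors of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Baldwin and Sivek conjecture that only finitely many knots are ribbon concordant to a given knot. Using unitary representation varieties, we prove this for predecessors of bounded simplicial volume, and likewise for ribbon cobordisms of rational homology spheres. We deduce the conjecture for all arborescent knots.
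\end{abstract}

\section{Introduction}

Knots lie in $S^3$, and manifolds are compact and oriented. We write $E(K)$ for the exterior of a knot $K$ and $\|\cdot\|$ for simplicial volume. We write $J\le K$, and call $J$ a \emph{predecessor} of $K$, if there is a smooth concordance from $J$ to $K$ without local maxima. This relation was introduced by Gordon \cite{Go}, and Agol \cite{Ag} showed that it is a partial order. Baldwin and Sivek \cite{BS} proposed the following.

\begin{conjecture}\label{conj}
Every knot has only finitely many predecessors.
\end{conjecture}

The general results so far concern fibered knots. Every knot has finitely many hyperbolic fibered predecessors \cite{BS}, and Baldwin, Hanselman and Sivek \cite{BHS} removed the word ``hyperbolic''. Agol and Ren \cite{AR} independently proved Conjecture \ref{conj} for fibered $K$. For such $K$ they also answered Gordon's question \cite[Question 6.4]{Go} whether $J\le K$ implies $\|E(J)\|\le\|E(K)\|$. These finiteness proofs depend on the monodromy. Our main result needs no fibration.

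\begin{theorem}\label{main}
For every knot $K$ and every $v\ge0$, only finitely many knots $J\le K$ satisfy $\|E(J)\|\le v$.
\end{theorem}

Thus Conjecture \ref{conj} holds for $K$ if and only if its predecessors have bounded volume, and a positive answer to Gordon's question implies the conjecture. We do not prove a general volume bound, so we do not obtain the conjecture for all knots. We do obtain it for the arborescent knots (Conway's algebraic knots), which include all 2-bridge, pretzel and Montesinos knots.

\begin{theorem}\label{arb}
Conjecture \ref{conj} holds for every arborescent knot. Moreover, every knot has only finitely many arborescent predecessors.
\end{theorem}

Both theorems come from statements about closed 3-manifolds. Write $Y'\le Y$ if there is a rational homology cobordism from $Y'$ to $Y$ obtained from $Y'\times I$ by attaching 1- and 2-handles.

\begin{theorem}\label{closed}
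For every rational homology sphere $Y$ and every $v\ge0$, only finitely many $Y'\le Y$ satisfy $\|Y'\|\le v$.
\end{theorem}

\begin{proposition}\label{zero}
If $Y'\le Y$ and $\|Y\|=0$, then $\|Y'\|=0$.
\end{proposition}

In particular a hyperbolic manifold never precedes a Seifert fibered one. This adds to the restrictions on geometries found by Daemi, Lidman, Vela-Vick and Wong \cite{DLVW}.

The proof of Theorem \ref{closed} uses the cobordisms only to verify the following condition. Put $R_N(Y)=\mathrm{Hom}(\pi_1(Y),\SU(N))$.

\begin{definition}
A family of closed 3-manifolds has Property F if, for each $N$, the varieties $R_N$ of its members have bounded dimension, and the Chern--Simons invariants of all their points lie in one finitely generated subgroup of $\R/\Z$.
\end{definition}

Theorem \ref{closed} is the combination of the next two results.

\begin{proposition}\label{hasF}
For each $Y$, the family of all $Y'\le Y$ has Property F.
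\end{proposition}

\begin{theorem}\label{Ffinite}
A family of rational homology spheres with Property F and bounded simplicial volume is finite.
\end{theorem}

\noindent{\bf Remarks on the method:} (1) The guiding idea is that of Boileau, Boyer, Reid and Wang \cite{BBRW} in their work on Simon's conjecture. An epimorphism from a fixed group places the representations of all its targets in one algebraic set, which has finite dimension and finitely many components. The division into a volume bound and an analysis of Dehn fillings is familiar from Soma \cite{So} and Agol--Liu \cite{AL}. Representation varieties of compact groups were applied to ribbon cobordisms in \cite{DLVW,Ag}.

(2) In our setting $\pi_1(Y)$ maps onto the group of the cobordism, not onto $\pi_1(Y')$. The hyperbolic holonomy of $Y'$ is not known to extend over the cobordism, so the canonical component used in \cite{BBRW} is unavailable. Unitary representations do extend. Our main task is to construct many of them, \emph{in a fixed dimension}, on a sequence of long Dehn fillings of a hyperbolic manifold. We obtain them from an ideal point of its character variety (Theorem \ref{hypflex}).

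\medskip
\noindent{\bf Organization of the paper:} Section 2 proves Proposition \ref{hasF} and turns Property F into a bound on torsion in homology. Section 3 constructs the representations. Section 4 proves Theorem \ref{Ffinite} and Proposition \ref{zero}, and Section 5 deduces the results for knots. Section 6 states what is left open.

\section{Preliminaries}

\subsection{Some notation}

The distance between slopes is denoted by $\Delta$. For a slope $d$ on a torus $T$, let $\theta_d\in H^1(T;\Z)$ be a primitive class vanishing on $d$. When we say that a smooth family of representations \emph{restricts} to a given family on $T$, we allow a smoothly varying conjugation. ``For sufficiently divisible $n$'' means for all multiples of some positive integer.

Let $\Reg_n$ be the regular representation of $\pi_1(T)/n\pi_1(T)$. A representation is \emph{$n$-regular on $T$} if it restricts to a multiple of $\Reg_n$. It is \emph{$n$-regular} if this holds on all boundary tori. Two $n$-regular representations into $\SU(N)$ can be glued along any homeomorphism of boundary tori.

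Let $\Pi$ be a pair of pants, so that
$$\pi_1(\Pi\times S^1)=\langle h,q_1,q_2,q_3\mid h\text{ central},\ q_1q_2q_3=1\rangle.$$
A \emph{Seifert block} is obtained by filling at most two boundary tori of $\Pi\times S^1$ along slopes $q_j^{\alpha_j}h^{\beta_j}$ with $\alpha_j\ge2$. Its fiber is $h$. A \emph{hyperbolic block} is a manifold whose interior is hyperbolic of finite volume.

Let $Y$ be an irreducible rational homology sphere. Either $Y$ is Seifert fibered over $S^2$ with at most three exceptional fibers, or it is a union of blocks glued in the pattern of a tree. To see this, use geometrization and cut the Seifert pieces further along vertical tori. The part over a M\"obius band is the block with $\alpha_1=\alpha_2=2$.

\subsection{Standard facts}

\begin{proof}[Proof of Proposition \ref{hasF}]
Let $W$ be the cobordism from $Y'$ to $Y$. Its dual handles have index 2 and 3, so $\pi_1(Y)\to\pi_1(W)$ is onto and $R_N(W)\subset R_N(Y)$. Also $\pi_1(W)$ is obtained from $\pi_1(Y')$ by adding equally many generators and relators, with nonsingular exponent-sum matrix. By Gerstenhaber and Rothaus \cite{GR}, such a system of equations is solvable in any compact connected Lie group. So $R_N(W)\to R_N(Y')$ is onto (compare \cite{Go,DLVW}).

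Hence $\dim R_N(Y')\le\dim R_N(Y)$, and every Chern--Simons value on $R_N(Y')$ is a value on $R_N(Y)$. The latter set of values is finite, because the invariant is constant on each of the finitely many components of $R_N(Y)$.
\end{proof}

We need two facts about group-theoretic Dehn filling. Hyperbolic blocks have virtually compact special and subgroup separable groups \cite{Wi,AGM}.

\medskip
\noindent(D1) \emph{Let $G$ be virtually compact special and hyperbolic relative to a finite family $\mathcal C$. Let $H_1,\dots,H_r$ be relatively quasiconvex subgroups whose intersections with conjugates of members of $\mathcal C$ are separable in those conjugates, and fix a finite subset of $G$. There are finite-index subgroups $\dot C<C$ with the following property. If $N_C\lhd C$ lies in $\dot C$ and $C/N_C$ is finite or two-ended for each $C$, then the quotient of $G$ by the normal closure of the $N_C$ is hyperbolic and virtually compact special. The groups $C/N_C$ embed in it as an almost malnormal family, the $H_i$ have quasiconvex images, and the finite subset injects.}

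\medskip
This combines the filling theorem \cite{Os}, Einstein's relative form \cite{Ei} of Wise's malnormal special quotient theorem, and the preservation of quasiconvexity under long and wide fillings \cite{GM}. Separability ensures that deep fillings are wide. The second fact is from the appendix to \cite{AGM}.

\medskip
\noindent(D2) \emph{Let $H$ be an infinite quasiconvex subgroup of a hyperbolic group $G$. There is a finite almost malnormal family $\mathcal C$ of quasiconvex subgroups, each virtually contained in $H$, such that sufficiently long peripherally finite $H$-fillings of $(G,\mathcal C)$ strictly decrease the height of $H$.}

\medskip
When $G$ is residually finite, (D2) applies to all sufficiently deep finite-index filling kernels. Quasiconvex subgroups have finite height, and height zero means finite.

\begin{lemma}\label{finitequot}
For sufficiently divisible $n$, the group of a block has a finite quotient whose kernel meets each $\pi_1(T)$ in $n\pi_1(T)$. For a Seifert block any $n\ge7$ will do, and the quotient can be taken nonabelian and depending only on the $\alpha_j$ and the $\beta_j$ mod $n$.
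\end{lemma}

\begin{proof}
For hyperbolic blocks use (D1) and residual finiteness. The Seifert case goes back to Hempel \cite{He}. If $\alpha_1=\alpha_2=2$, then $\pi_1(T)$ has index two and we divide by $n\pi_1(T)$. Otherwise impose $q_j^n=1$ on the unfilled tori. The result is the group of a closed Seifert orbifold with hyperbolic base. In it $h$ has infinite order, and $\langle h^n\rangle$ is separable \cite{Sc}. The quotient by $\langle h^n\rangle$ is therefore nonabelian and residually finite, and each $\pi_1(T)/n\pi_1(T)$ injects.
\end{proof}

Two copies of the regular representation of such a quotient give an $n$-regular special unitary representation of the block.

\subsection{Varying the Chern--Simons invariant}

The computation below is in the spirit of Kirk and Klassen \cite{KK}.

\begin{lemma}\label{twist}
Let $Y$ belong to a family with Property F. Write $Y=S\cup R$, where $S$ is connected and meets $R$ in tori $T_1,\dots,T_k$ carrying slopes $d_1,\dots,d_k$. Suppose given:
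\begin{itemize}
\item unitary representations $\sigma_l$ of $\pi_1(S)$, of dimensions $n_l$, whose sum lies in $\SU(N)$;
\item integers $a_l$ with $\sum n_la_l=0$ and $a=\sum n_la_l^2>0$;
\item a smooth family $\rho_t$, $t\in(-\epsilon,\epsilon)^k$, of $\SU(N)$-representations of the components of $R$, restricting on $T_j$ to $\bigoplus_l\sigma_l\otimes\exp(2\pi i\,a_lt_j\theta_{d_j})$.
\end{itemize}
Let $Z$ be the filling of $S$ along the $d_j$. Then the exponent of the torsion subgroup of $H_1(Z)$ is bounded in terms of the family and $N,a,k,\epsilon$.
\end{lemma}

\begin{proof}
Represent $\theta_{d_j}$ by a closed 1-form $\theta_j$. A character $\eta:H_1(Z)\to\U(1)$ restricts on $T_j$ to $\exp(2\pi it_j\theta_j)$ for some $t\in\R^k$. If $t\in(-\epsilon,\epsilon)^k$, then $\bigoplus\sigma_l\otimes\eta^{a_l}$ and $\rho_t$ glue to a point of $R_N(Y)$. Call its Chern--Simons invariant $c(\eta,t)$.

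On the double $DS=S\cup(\partial S\times I)\cup-S$, let $L=L(\eta,t)$ be the $\U(1)$-connection which is flat with holonomy $\eta$ on $S$, equals $2\pi i\,ut_j\theta_j$ on $T_j\times\{u\}$, and is trivial on $-S$. Pull the $\sigma_l$ back by the folding map $DS\to S$. The path $\rho_{ut}$, $u\in I$, gives a connection on $R\times I$ which is flat on each slice and agrees with $\bigoplus\sigma_l\otimes L^{a_l}$ on $\partial R\times I$. Its curvature is a multiple of $du$, so its second Chern form vanishes, and so does its Chern--Simons invariant on $\partial(R\times I)$. Additivity of the Chern--Simons integral gives
$$c(\eta,t)-c(1,0)=\mathrm{cs}\Big(DS,\ \bigoplus\sigma_l\otimes L^{a_l}\Big).$$

Call $\eta$ \emph{small} if $t$ can be chosen with all $|t_j|<\epsilon/2$. Take small $\eta,\eta'$, with connections $L,L'$. Extend $L$, $L'$ and the $\sigma_l$, as bundles with connection, over a 4-manifold bounded by $DS$. This is possible because products of spaces $B\U(m)$ have trivial third oriented bordism group. Let $x,x'$ be the first Chern forms of $L,L'$. For special unitary bundles $c_2=-\mathrm{ch}_2$, so
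$$c(\eta\eta',t+t')-c(\eta,t)-c(\eta',t')+c(1,0)=\pm a\int x\wedge x'.$$

Modulo $\Z$, the integral depends only on $(DS,L,L')$. It is unchanged if we replace $-S$ by the filling solid tori, still with trivial connections. Near these solid tori the connections have the form $f\theta_j$ and $f'\theta_j$. Deforming $f,f'$ to constants changes nothing either, as $\theta_j\wedge\theta_j=0$. We arrive at the flat connections $\eta,\eta'$ on $Z$. Thus the integral is, up to sign, the linking pairing $\lambda(\eta,\eta')$ of their first Chern classes.

The finitely generated group in Property F has torsion of some finite order $m$. So $ma\lambda$ vanishes on the subgroup generated by the small characters. Cover $(\R/\Z)^k$ by $b$ cubes of side less than $\epsilon/2$. Characters whose parameters lie in one cube differ by a small character, so that subgroup has index at most $b$. Hence $ma(b!)^2\lambda=0$. Every torsion class in $H^2(Z)$ is the Chern class of a character, and the linking pairing is nondegenerate. The lemma follows.
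\end{proof}

Taking $S=Y$, two trivial characters and $(a_1,a_2)=(1,-1)$ bounds the exponent of the torsion of $H_1(Y)$ itself.

\section{Flexible representations}

\subsection{Dehn filling}

Let $M$ have toral boundary, and fix $n$. Distinguish some boundary tori $T_1,\dots,T_k$, with slopes $d_j$, and put $P_j=\pi_1(T_j)$.

\begin{definition}
A representation $\rho:\pi_1(M)\to\SU(N)$ is flexible along $d_1,\dots,d_k$ if it is $n$-regular on the other boundary tori and the following hold.
\begin{enumerate}
\item Each eigenspace of $\rho(d_j)$ has dimension at least $2$, and $P_j$ acts on it with determinant one.
\item Diagonalize each $\rho|P_j$. Let $X=(X_1,\dots,X_k)$ range over small real diagonal matrices, with $X_j$ traceless on each eigenspace of $\rho(d_j)$. Then $\rho$ lies in a smooth family $\rho_X$ of $\SU(N)$-representations which restricts to $\rho\cdot\exp(2\pi i\theta_{d_j}X_j)$ on $T_j$, and to $\rho$ on the other boundary tori.
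\end{enumerate}
\end{definition}

\begin{lemma}\label{fill}
Let $\rho$ be flexible, and let $s_j$ be slopes with all $\Delta(s_j,d_j)$ sufficiently large. Then some $\rho_X$ with $\|X_j\|\le1/\Delta(s_j,d_j)$ kills every $s_j$.
\end{lemma}

\begin{proof}
On each eigenspace of $\rho(d_j)$, condition (1) lets us write the eigenvalues of $\rho(s_j)$ as $e^{-2\pi iy_l}$ with $|y_l|\le1$ and $\sum y_l=0$. Give $X_j$ the entries $y_l/\theta_{d_j}(s_j)$.
\end{proof}

\subsection{Seifert blocks}

\begin{lemma}\label{seifflex}
Let $n\ge7$. Distinguish some, but not all, boundary tori of a Seifert block. Then it has a nonabelian representation which is flexible along the fiber, and which depends only on the $\alpha_j$ and the $\beta_j$ mod $n$.
\end{lemma}

\begin{proof}
We may suppose that $q_1$ lies on a distinguished torus and $q_3$ on an undistinguished one. Put $\alpha=\alpha_2$ if the second torus is filled, and $\alpha=n$ otherwise. Let $m=2n\alpha$ and let $\zeta^n=1$. Let $C_3\subset\SU(m)$ be the conjugacy class having all $n$th roots of unity as eigenvalues, with equal multiplicities. If the second torus is filled, define $C_2$ in the same way using the $\alpha$th roots of $\zeta^{-\beta_2}$. Otherwise put $C_2=C_3$.

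A generic pair $(x_2,x_3)\in C_2\times C_3$ is irreducible. Indeed, consider the pairs preserving some $r$-dimensional subspace, with given multiplicities $m'$ on it and $m''$ on its complement. They have codimension at least $2r(m-r)-2\sum m'm''$, the sum being over the eigenvalues of both classes. By Cauchy--Schwarz this is at least $2r(m-r)(1-1/\alpha-1/n)>0$.

Take an irreducible pair, put $x_1=(x_2x_3)^{-1}$, and send $q_j\mapsto x_j$ and $h\mapsto\zeta I$. The map $(g_1,g_2,g_3)\mapsto\prod g_jx_jg_j^{-1}$ is a submersion to $\SU(m)$ at the identity, since the cokernel of its derivative is the centralizer of the $x_j$ in $\mathfrak{su}(m)$. So after any small change of the $x_j$ in $\SU(m)$, smoothly varying conjugates still have product $1$. The direct sum over all $\zeta$ is the required representation.
\end{proof}

\begin{corollary}\label{uniform}
Given $n\ge7$, there are $N$ and $A$ such that every Seifert block has a nonabelian $n$-regular representation into $\SU(N)$. If the block has fibers of order greater than $A$, this is a sum of copies of some $\rho_X$ as in Lemma \ref{fill}. Here $\rho$ comes from a fixed finite list, and the tori around those fibers are distinguished.
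\end{corollary}

\begin{proof}
Lemmas \ref{seifflex} and \ref{fill}, applied to $\Pi\times S^1$, treat the blocks with $\alpha_1,\alpha_2>A_0$ for some $A_0$. Apply them again in the finitely many cases where the second torus is unfilled, or where $\alpha_2\le A_0$ and $\beta_2$ mod $n$ is given. This treats $\alpha_1>A$ for some $A\ge A_0$. Lemma \ref{finitequot} treats the rest with finitely many representations. Take a common multiple of the dimensions.
\end{proof}

\subsection{A virtually free quotient}

We now turn to the hyperbolic analogue of Lemma \ref{seifflex}.

\begin{theorem}\label{hypflex}
Let $M$ be a hyperbolic block, with distinguished tori $T_1,\dots,T_k$ $(k\ge1)$ carrying slopes $c_j$. There are slopes $d_j\ne c_j$ such that, for sufficiently divisible $n$, some representation of $\pi_1(M)$ is flexible along $d_1,\dots,d_k$.
\end{theorem}

The representation will factor through the following quotient.

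\begin{proposition}\label{vfree}
There are slopes $d_j\ne c_j$ such that, for sufficiently divisible $n$, the group $\pi=\pi_1(M)$ has a quotient $\Lambda$ with these properties.
\begin{enumerate}
\item $\Lambda$ is not virtually cyclic. It acts cocompactly on a tree $\T$, without inversions and with finite stabilizers.
\item $P_j$ acts by translations on a line $\ell_j\subset\T$, with kernel $\langle d_j\rangle$. Its image is the whole stabilizer of $\ell_j$, and the $\ell_j$ lie in distinct orbits.
\item For every other boundary torus $T$, the image of $\pi_1(T)$ is $\pi_1(T)/n\pi_1(T)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{An ideal point.} Choose a slope on each undistinguished torus as well. The squared traces of all the chosen slopes are local coordinates on the $\SL(2,\C)$-character variety at a discrete faithful character \cite[Appendix B]{BP}. So there is a curve through this character on which the undistinguished cusps stay parabolic, and the functions $\mathrm{tr}^2(c_j)$ are equal and nonconstant. Take an ideal point where they have a pole.

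By Culler--Shalen theory \cite{CS}, $\pi$ acts on the tree of a valuation, through a faithful representation over a function field. The undistinguished peripheral groups fix vertices, and each $c_j$ has an axis. Hence $P_j$ translates along that axis, with kernel generated by a slope $d_j\ne c_j$. There is a dual essential surface which misses the undistinguished tori and meets $T_j$ in curves of slope $d_j$. Let $\T_0$ be its Bass--Serre tree, with vertex groups $H_1,\dots,H_r$. Each $H_i$ fixes a vertex of the valuation tree, so $P_j$ has an axis in $\T_0$.

The $H_i$ are geometrically finite, hence relatively quasiconvex. Otherwise, by tameness and the covering theorem (see \cite{AFW}), some $H_i$ would contain a nonabelian group normal in a finite-index subgroup of $\pi$. The fixed set of this group in the valuation tree would be invariant under a power of $c_1$, and so contain its axis. But the pointwise stabilizer of a line in that tree is abelian.

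\emph{A first quotient.} The edge groups are separable. So there is a finite-index normal subgroup $\pi'$, with $\pi/\pi'$ nonabelian, such that the axes of the $P_j$ immerse in $\T_0/\pi'$. Let $\Lambda_0$ be the quotient of $\pi$ by the normal closure of the groups $H_i\cap\pi'$. It acts on the universal cover of $\T_0/\pi'$. In $\Lambda_0$ the $H_i$ have finite image and the $P_j$ have infinite image.

\emph{Further fillings.} Kill $d_j^n$ in $P_j$, and $n\pi_1(T)$ in the other cusp groups. For sufficiently divisible $n$, (D1) gives a quotient $G$ of $\pi$ such that:
\begin{itemize}
\item $G$ is hyperbolic and virtually compact special, and $\pi\to\Lambda_0$ factors through it;
\item the images of the $H_i$ are quasiconvex;
\item the images of the $P_j$ form an almost malnormal family of two-ended groups;
\item condition (3) holds in $G$.
\end{itemize}
We now follow the induction on height in \cite{AGM}. If some $H_i$ has infinite image, let $\mathcal C$ be the family given by (D2). Its members have finite image in $\Lambda_0$. So it stays almost malnormal when we add the images of the $P_j$, and $G$ is hyperbolic relative to the enlarged family. Apply (D1) with trivial kernels in the $P_j$, and with deep finite-index kernels in the members of $\mathcal C$, chosen to die in $\Lambda_0$. The four properties persist and the height of $H_i$ drops. Treating the $H_i$ in turn, we may assume that all have finite image in $G$.

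Let $\Gamma$ be the normal closure of the groups $H_i\cap\ker(\pi\to G)$, and put $\Lambda=\pi/\Gamma$. As $\Gamma$ is generated by elliptic elements, $\T=\T_0/\Gamma$ is a tree. Its vertex stabilizers are finite and inject in $G$, which gives (3). The image of $P_j$ is infinite and abelian, so it translates along a line $\ell_j$, with kernel $\langle d_j\rangle$.

The stabilizer of $\ell_j$ contains the image of $P_j$ with finite index. By almost malnormality the two groups have the same image in $G$. The stabilizer injects in $G$, because its kernel is finite and so fixes a vertex. Hence the two groups are equal. Almost malnormality also shows that the $\ell_j$ lie in distinct orbits. Finally, if $\Lambda$ were virtually cyclic it would stabilize $\ell_1$ and be abelian, whereas it maps onto $\pi/\pi'$.
\end{proof}

\subsection{Proof of Theorem \ref{hypflex}}

We bend a monomial representation of $\Lambda$ along the edges of $\T$, and show that after a small bending the eigenvalues of the $P_j$ can be moved freely.

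Call the translates of the $\ell_j$ \emph{axes}, and orient them invariantly. Let $P_\ell$ be the stabilizer of an axis $\ell$, and $D_\ell$ its torsion subgroup, which fixes $\ell$ pointwise. Since the action is proper and cocompact, at most $\nu$ axes contain any one edge, for some $\nu$. Distinct axes have bounded intersection, and so $P_\ell\cap P_{\ell'}\subset D_\ell$.

\medskip
\noindent\emph{Step 1: a finite quotient.} Choose edges $e_j'\subset\ell_j$ lying on no other $\ell_i$. Then choose edges $e_j\subset\ell_j$ lying on no other axis through any $e_i'$. Finitely generated subgroups of the virtually free group $\Lambda$ are separable. So an edge not on $\ell$ is not on $F_0\ell$, for all sufficiently deep finite-index subgroups $F_0$. There are finitely many orbits of pairs of intersecting axes. Hence there is a free normal subgroup $F_0$ of finite index such that:
\begin{itemize}
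\item[(a)] the only axis through $e_j'$ containing an edge of $F_0\{e_1,\dots,e_k\}$ is $\ell_j$, and all such edges of $\ell_j$ lie in $F_0e_j$;
\item[(b)] distinct intersecting axes have distinct images in $\T/F_0$.
\end{itemize}
By (b), each axis projects to an embedded circle, and axes with the same image are $F_0$-translates. All this persists for normal subgroups of finite index inside $F_0$.

Let $p>2\nu$ be divisible by every $2|D_\ell|$. Put $F=[F_0,F_0]F_0^p$ and $Q=\Lambda/F$, and denote images in $Q$ by bars. Embedded circles are primitive in homology and $F_0$ has rank at least two. So $p$ divides both $[\bar P_\ell:\bar D_\ell]$ and $[Q:\bar P_\ell]$. We claim:
\begin{itemize}
\item[(c)] if distinct axes $\ell,\ell'$ intersect, then $\bar P_\ell\cap\bar P_{\ell'}\subset\bar D_\ell$.
\end{itemize}
Let $x$ be a common vertex, and suppose that $g\in P_\ell$ and $g'\in P_{\ell'}$ agree in $Q$. The paths $[x,gx]$ and $[x,g'x]$ give the same 1-chain mod $p$ in $\T/F_0$. It is supported on the intersection of two distinct circles, so it vanishes on an edge of each. After multiplying $g$ and $g'$ by elements of $P_\ell\cap F$ and $P_{\ell'}\cap F$, both paths therefore project to embedded arcs, possibly constant. These arcs coincide, so $gx=g'x$. As $F$ acts freely, $g=g'\in D_\ell$. This proves (c).

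\medskip
\noindent\emph{Step 2: a monomial representation.} Choose a small class $\phi\in H^1(F;\R)=H^1(\T/F;\R)$ whose $Q$-translates sum to zero, and which takes distinct values on the distinct translates of the circle $\bar\ell$ covered by any axis $\ell$. This is possible because the difference of two such circles is a nonzero class with $Q$-average zero. Let $\rho_0=\mathrm{Ind}_F^\Lambda e^{i\phi}$, of dimension $N=|Q|$, with basis indexed by $Q$. On finite subgroups it is a multiple of the regular representation.

Let $\gamma_\ell$ be the positive generator of $P_\ell\cap F$. It acts on the $q$th basis vector by $e^{i\phi(q^{-1}\bar\ell)}$, so its eigenspaces are spanned by the cosets $\bar P_\ell q$. On each of them $P_\ell$ acts by the representation induced from a character of $\langle\gamma_\ell\rangle$. Thus $\rho_0|P_\ell$ is a sum of distinct characters.

The determinant of $P_\ell$ on each eigenspace of $D_\ell$ is trivial. Indeed, it is the same as for $\phi=0$, because the translates of $\phi$ sum to zero. For $\phi=0$ it is the $[Q:\bar P_\ell]$th power of a character of order dividing $2|D_\ell|$. Likewise $\det\rho_0$ is the sign of the regular permutation representation of $Q$. This is trivial because $Q$ contains $(\Z/2)^2$.

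\medskip
\noindent\emph{Step 3: bending.} Let $\mathcal Z$ be the set of functions $u$ from oriented edges to $\U(N)$ with $u_{\bar e}=u_e^{-1}$ and $u_{ge}=\rho_0(g)u_e\rho_0(g)^{-1}$. It is a product of centralizers, hence a manifold. For a vertex $x$, the formula
$$\rho_u^x(g)=u_{[x,gx]}\,\rho_0(g),$$
where $u_{[x,gx]}$ is the ordered product along the path, defines a representation of $\Lambda$. Its conjugacy class does not depend on $x$, and it agrees with $\rho_0$ on the stabilizer of $x$. For $u$ near $1$ it restricts on $P_j$ to $\rho_0\cdot\exp(2\pi i\theta_{d_j}X_j)$, with $X_j$ small, real and diagonal. As the characters of $\rho_0|P_j$ are distinct, the map $\Theta(u)=(X_1,\dots,X_k)$ is smooth.

A covector on the target of $\Theta$ gives a weight to each eigenline of each $P_j$. We record it as a $\rho_0$-equivariant family of Hermitian matrices $\Xi_\ell(x)$, for vertices $x\in\ell$, such that
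\begin{equation}\label{transport}
\Xi_\ell(x)=u_e\,\Xi_\ell(y)\,u_e^{-1}\quad\text{for each edge $e\subset\ell$ from $x$ to $y$.}
\end{equation}
Here $\Xi_\ell(x)$ acts on the eigenlines of $\rho_u^x(P_\ell)$ by the weights divided by $|D_\ell|$. Replace $u_e$ by $\exp(tb)u_e$ on one orbit of edges, where $b$ is skew-Hermitian and commutes with $\rho_0(\Lambda_e)$. By the first-order formula for eigenvalues, the derivative of the covector is a nonzero constant times $\mathrm{tr}\big(b\sum_{\ell\supset e}\pm\Xi_\ell(x)\big)$, where the signs compare orientations. The sum also commutes with $\rho_0(\Lambda_e)$. So the covector annihilates the image of $d\Theta_u$ exactly when
\begin{equation}\label{balance}
\sum_{\ell\supset e}\pm\,\Xi_\ell(x)=0\quad\text{for each edge $e$, with initial vertex $x$.}
\end{equation}
We then call $\Xi$ a \emph{relation at $u$}.

Call $\Xi$ \emph{basic} if each $\Xi_\ell(x)$ lies in $\rho_0(\C[D_\ell])$. For such $\Xi$, conditions (\ref{transport}) and (\ref{balance}) do not involve $u$. Let $\delta(u)$ list the traces of the $X_j$ on the eigenspaces of the $d_j$. The covectors annihilating $d\delta_u$ are precisely the basic relations. Hence $\delta$ has constant rank, and $\mathcal Z_0=\delta^{-1}(0)$ is a submanifold near $1$.

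It suffices to find $u\in\mathcal Z_0$ near $1$ at which every relation is basic. At such a point $\Theta|\mathcal Z_0$ is a submersion to the space of $X$ that are traceless on all eigenspaces, and a local section gives the required family. Its determinant is $e^{i\psi}$, for a small homomorphism $\psi:\Lambda\to\R$ vanishing on all boundary groups. Twisting by $e^{-i\psi/N}$ puts the family in $\SU(N)$.

\medskip
\noindent\emph{Step 4: relations at $u=1$.} Here $\Xi_\ell$ does not depend on $x$. On the span of each coset of $\bar P_\ell$, it is a linear combination of the matrices $\rho_0(g)$, with $g$ running over representatives of $\bar P_\ell$. The entries of $\rho_0(g)$ are in positions $(\bar gq,q)$. If $\bar g\notin\bar D_\ell$, then by (c) no other term of (\ref{balance}) has an entry there, so the coefficient of $\rho_0(g)$ is zero. Thus $\Xi_\ell$ acts on the span of $\bar P_\ell q$ as $\rho_0(f_{\ell,q})$, for some $f_{\ell,q}\in\C[D_\ell]$. The relation is basic if and only if $f_{\ell_j,q}=f_{\ell_j,1}$ for all $j$ and $q$.

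\medskip
\noindent\emph{Step 5: the other relations do not persist.} Let $u(t)$ be a curve in $\mathcal Z_0$ with $u(0)=1$ and $u'(0)=b$. Suppose that relations $\Xi^t$ at $u(t)$ converge to $\Xi$, along a sequence $t\to0$. Let $x$ be the initial vertex of $e_j'$. For $\ell\supset e_j'$ put $B_\ell=\sum_{e\subset[x,\gamma_\ell x]}b_e$. Summing (\ref{transport}) along this path gives
$$\Xi^t_\ell(x)-\rho_0(\gamma_\ell)\,\Xi^t_\ell(x)\,\rho_0(\gamma_\ell)^{-1}=t\,[B_\ell,\Xi_\ell]+o(t).$$
If $q\notin\bar P_\ell$, the $(1,q)$ entry of the left side is $(1-\kappa_{\ell,q})\Xi^t_\ell(x)_{1q}$, with $\kappa_{\ell,q}\ne1$. Also $B_\ell$ commutes with $\rho_0(D_\ell)$. Dividing (\ref{balance}) at $e_j'$ by $t$ and passing to the limit, we get
\begin{equation}\label{second}
\sum_{\ell\supset e_j'}\pm\frac{\big(B_\ell\,\rho_0(f_{\ell,q}-f_{\ell,1})\big)_{1q}}{1-\kappa_{\ell,q}}=0
\qquad\text{for all }q\notin\bigcup_{\ell\supset e_j'}\bar P_\ell .
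\end{equation}

We first find a complexified tangent vector $b$ for which (\ref{second}) forces $\Xi$ to be basic. A coset $\bar P_{\ell_j}q\ne\bar P_{\ell_j}$ contains more than $2\nu$ orbits of $\bar D_{\ell_j}$. For any other axis $\ell$ through $e_j$ or $e_j'$, (c) shows that $\bar P_\ell$ meets at most one of them. So we can choose one $q$ in each such coset with $\bar D_{\ell_j}q$ disjoint from all these $\bar P_\ell$. An equivariant family of complex matrices $b_e$ is determined by its first rows on representatives of the $F$-orbits of edges, and these rows are arbitrary. Let the first row of $b_{e_j}$ be the indicator function of the chosen elements, and let the first rows vanish on all other orbits.

By equivariance, whenever $e\subset\ell$ the matrix $b_e$ has no entry joining two elements of one coset of $\bar P_\ell$. Hence $d\Theta_1(b)=0$. By (a), only $\ell_j$ contributes to (\ref{second}). Since $\bar\ell_j$ is embedded, the first row of $B_{\ell_j}$ has the same support as that of $b_{e_j}$. For a chosen $q$, the equations (\ref{second}) indexed by $\bar D_{\ell_j}q$ now say that every coefficient of $f_{\ell_j,q}-f_{\ell_j,1}$ vanishes. So $\Xi$ is basic.

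The equations (\ref{second}) are bilinear in $(b,\Xi)$ and hold for all basic $\Xi$. Having no other solutions is therefore a nonempty Zariski-open condition on $b\in(\ker d\Theta_1)\otimes\C$. It follows that it holds for some real $b\in\ker d\Theta_1\subset T_1\mathcal Z_0$. Take $u(t)$ with this derivative. If there were non-basic relations along a sequence $t\to0$, we could choose them of unit norm and orthogonal to the basic relations. A limit of them would satisfy (\ref{second}) and so be basic, which is absurd. This completes the proof. \qed

\subsection{Families on a fixed block}

To control gluing maps, simpler families are enough.

\begin{lemma}\label{monomial}
Let $T$ be a boundary torus of a block $B$. The following holds for the fiber $d$ if $B$ is Seifert, and for at least two slopes $d$ if $B$ is hyperbolic. For sufficiently divisible $n$, there are a finite list $\mathcal A=-\mathcal A$ of integers, not all zero, and a smooth family $\rho_t$ $(t\in\R)$ of special unitary representations of $\pi_1(B)$. It restricts on $T$ to
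$$\Reg_n\otimes\bigoplus_{a\in\mathcal A}\exp(2\pi i\,at\theta_d),$$
and on the other boundary tori to a multiple of $\Reg_n$.
\end{lemma}

\begin{proof}
We find a finite cover $B'$ and a class $\phi\in H^1(B';\Z)$ which is a multiple of $\theta_d$ on each torus over $T$, is nonzero on one of them, and vanishes on the other boundary tori.

For Seifert $B$, the cover from Lemma \ref{finitequot} has at least two tori over $T$, since its deck group is nonabelian. Take $\phi$ dual to a vertical annulus joining two of them. For hyperbolic $B$, apply Proposition \ref{vfree} with only $T$ distinguished. Pull back a class on $\T/F_0$ which is nonzero on the image of $\ell_1$. Repeating with $c_1=d$ gives a second slope.

By Lemma \ref{finitequot} we may pass to a further cover whose boundary groups are all $n\Z^2$. Scale $\phi$ so that the multiples of $\theta_d$ are integral. Then induce $e^{2\pi it\phi}\oplus e^{-2\pi it\phi}$ to $\pi_1(B)$. Mackey's formula gives the stated restrictions.
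\end{proof}

\section{Results for rational homology spheres}

\subsection{Proof of Theorem \ref{Ffinite}}

The prime summands of the members of the family again have Property F and bounded volume. Suppose that there are finitely many of them. By residual finiteness, for some $N$ each one has a noncentral representation into $\SU(N)$. Conjugating these independently shows that a member with $r$ summands has $\dim R_N\ge r$. So $r$ is bounded and the family is finite.

It remains to rule out an infinite sequence of distinct irreducible $Y_i$. We pass to subsequences freely.

\medskip
\noindent\emph{Small Seifert manifolds.} Suppose that the $Y_i$ fiber over $S^2$ with at most three exceptional fibers. By Lemma \ref{twist} the order of $H_1(Y_i)$ is bounded. This excludes lens spaces. If there are three fibers of bounded orders, it leaves finitely many Euler numbers, hence finitely many manifolds. So suppose $\alpha_1\to\infty$.

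Send $h$ to the identity, and $q_2,q_3$ to rotations in $\mathrm{SO}(3)\subset\SU(3)$ of orders dividing $\alpha_2,\alpha_3$, with angles in $[2\pi/3,\pi]$. As the angle between their axes varies, the rotation angle of $q_1$ runs smoothly through $(\pi/3,\pi)$. Start at a multiple of $2\pi/\alpha_1$ close to $2\pi/3$. Apply Lemma \ref{twist} to the solid torus $S$ around the first fiber, with $d=h$ and $(a_l)=(1,-1,0)$. Since $H_1(Z)=\Z/\alpha_1$, we get a contradiction.

\medskip
\noindent\emph{The number of blocks.} We may now assume that each $Y_i$ is a tree of blocks. The hyperbolic blocks are bounded in number and in volume. By the J{\o}rgensen--Thurston theorem \cite{Th}, we may assume that each is either independent of $i$, or is a filling $M(s_{i1},\dots,s_{ik})$ of a fixed hyperbolic block, with the slopes $s_{ij}$ distinct for each fixed $j$.

Only finitely many slopes lie within a given distance of two distinct slopes. So we may assume that $\Delta(s_{ij},d)\to\infty$ for all slopes $d$ on $T_j$ except possibly one, which we call $c_j$. Apply Theorem \ref{hypflex}, with a single $n\ge7$ that is sufficiently divisible for all these fixed manifolds. By Lemmas \ref{finitequot} and \ref{fill} and Corollary \ref{uniform}, there is an $N$ such that, for large $i$, every block of $Y_i$ has an $n$-regular representation into $\SU(N)$. It is nonabelian on the Seifert blocks.

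Glue these representations one block at a time. At each stage we may conjugate the new block by the centralizer in $\U(N)$ of the attaching torus. This centralizer is connected, and its own centralizer is abelian. So it moves a nonabelian representation in a family of positive dimension. Hence $\dim R_N(Y_i)$ is at least the number of Seifert blocks minus one, and the number of blocks is bounded.

\medskip
\noindent\emph{The filling slopes.} Suppose that some hyperbolic block varies with $i$, or that the order of some exceptional fiber tends to infinity. Let $S$ be a corresponding filling solid torus, with meridian $s_i$. The representation of its block is a sum of copies of some $\rho_X$, and we may assume that $\rho$ is fixed. It is flexible along a slope $d$ on $\partial S$ with $\Delta(s_i,d)\to\infty$, and the component of $X$ belonging to $\partial S$ tends to zero.

In one copy, add $t$ and $-t$ to two entries of that component which lie in the same eigenspace of $\rho(d)$. This is possible for $|t|<\epsilon$, with $\epsilon$ independent of $i$. The family stays $n$-regular on the boundary of the block, so it extends over the other blocks. Lemma \ref{twist}, with $(a_l)=(1,-1,0,\dots,0)$, bounds the order of $H_1(Z)=\Z/\Delta(s_i,d)$. This is a contradiction. We may therefore assume that the blocks and the tree are independent of $i$.

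\medskip
\noindent\emph{The gluing maps.} Call the slopes provided by Lemma \ref{monomial} \emph{preferred}, fixing two on each boundary torus of a hyperbolic block. Let $S$ be a connected union of blocks, or a collar inserted at a gluing torus. On each boundary torus $T_j$ of $S$, take a preferred slope $d_j$ of the adjacent outside block $B_j$. We claim that the torsion of $H_1(S(d_1,\dots,d_k))$ has bounded exponent.

The $B_j$ are distinct, since the pattern is a tree. Take $n$ sufficiently divisible, let $\mathcal A_j$ be the list for $(B_j,T_j,d_j)$, and let $\mathcal A$ list all products $a_1\cdots a_k$ with $a_j\in\mathcal A_j$. On $B_j$, sum the representations $\rho_{ct_j}$ as $c$ runs over the products from the other lists. The sum restricts on $T_j$ to $\Reg_n\otimes\bigoplus_{a\in\mathcal A}\exp(2\pi iat_j\theta_{d_j})$. By Lemma \ref{finitequot}, for some fixed $m$ every block has an $n$-regular representation into $\SU(mn^2)$. Hence so does $S$; call it $\sigma$. Take $m$ copies of the family on each $B_j$, and extend over the remaining blocks. Lemma \ref{twist}, with all $\sigma_l=\sigma$ and $(a_l)=\mathcal A$, proves the claim.

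For a collar, the claim bounds the distance between preferred slopes from the two sides. So we may assume the following.
\begin{itemize}
\item Gluings between hyperbolic blocks are constant.
\item The fiber of a Seifert block is a constant slope on any adjacent hyperbolic block.
\item The distance between the fibers of adjacent Seifert blocks is constant.
\end{itemize}
This leaves finitely many gluing maps, up to Dehn twists along fibers. Thus we may assume that $Y_i$ is obtained from $Y_1$ by such twists.

Let $S$ be a maximal connected union of Seifert blocks with matching fibers. It fibers over a planar surface. Twists can be moved between its tori along vertical annuli, so $Y_i$ is determined by the total twists $m_S(i)\in\Z$. On each boundary torus of $S$, choose an outside preferred slope different from the fiber of $S$. The resulting filling $Z$ is Seifert fibered over $S^2$, with a fixed list of multiplicities. Its Euler number is $e=e_0\pm m_S(i)$ with $e_0$ constant, because twists along neighboring fibers preserve the filling slopes. If $e\ne0$, then $|H_1(Z)|$ is $|e|$ times the product of the multiplicities. This group has bounded rank, and bounded exponent by the claim. So every $m_S(i)$ is bounded, contradicting the distinctness of the $Y_i$. \qed

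\subsection{Proof of Proposition \ref{zero}}

Choose a closed arithmetic hyperbolic 3-manifold $X$ derived from a quaternion algebra over a cubic field with one complex place. The algebra ramifies at the real place. So the holonomy $\rho:\pi_1(X)\to\SL(2,\C)$ becomes conjugate into $\SU(2)$ after applying some automorphism $\tau$ of $\C$.

Suppose that $\|Y'\|>0$. Sun \cite{Su} proved that such a manifold has, for any closed oriented 3-manifold, a finite cover mapping to it with degree one. Let $f:Y''\to X$ be such a map, and let $\alpha:\pi_1(Y')\to\SL(N,\C)$ be induced from $\rho f_*$. Then $\tau\alpha$ is conjugate into $\SU(N)$, so it extends over the cobordism $W$ as in \S2.2. Applying $\tau^{-1}$, we see that $\alpha$ extends over $W$.

The Borel class in $H^3(\SL(N,\C)^\delta;\R)$ is bounded, is additive under direct sums, and for $N=2$ is the volume class \cite{BBI}. Passing to a regular cover, where $\alpha$ splits, shows that its value on $(Y',\alpha)$ equals its value on $(Y'',\rho f_*)$. This is $\pm\mathrm{vol}(X)\ne0$. Since $[Y']=[Y]$ in $H_3(W)$, a bounded class is nonzero on $[Y]$. Hence $\|Y\|>0$. \qed

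\section{Results for knots}

If $J\le K$, the exterior of the concordance is a homology cobordism obtained from $E(J)\times I$ by attaching 1- and 2-handles \cite{Go}.

\begin{proof}[Proof of Theorem \ref{main}]
Let $Y_J$ be the homology sphere obtained by splicing $E(J)$ with the figure-eight knot exterior $E_0$. Gluing $E_0\times I$ to the exterior of the concordance shows that $Y_J\le Y_K$. For nontrivial $J$ we have $\|Y_J\|=\|E(J)\|+\|E_0\|$. By Theorem \ref{closed}, only finitely many $Y_J$ occur.

As $E_0$ is hyperbolic, the splicing torus is one of the finitely many JSJ tori of $Y_J$. So there are finitely many possibilities for $E(J)$, and hence for $J$ by Gordon and Luecke \cite{GL}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{arb}]
Let $\Sigma(K)$ be the double branched cover of $K$. If $J\le K$, the double cover branched over the concordance gives $\Sigma(J)\le\Sigma(K)$ (see \cite{DLVW}). The double branched cover of an arborescent knot is a connected sum of graph manifolds, so it has simplicial volume zero. If either $J$ or $K$ is arborescent, it follows that $\|\Sigma(J)\|=0$, using Proposition \ref{zero} in the second case. By Theorem \ref{closed}, only finitely many $\Sigma(J)$ occur.

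Each of these is the double branched cover of only finitely many knots. Indeed, the prime factors of $J$ correspond to the prime summands of $\Sigma(J)$, so we may take $\Sigma(J)$ irreducible. If it is Seifert fibered, then by the orbifold theorem \cite{BP} and \cite{Du}, $J$ is a torus knot or a Montesinos knot. The Seifert invariants then leave finitely many choices. Otherwise $\Sigma(J)$ is Haken and not Seifert fibered, and it has finitely many involutions up to conjugacy \cite{Zi}.
\end{proof}

\section{Possible extensions}

By Theorem \ref{main}, what remains of Conjecture \ref{conj} is to bound $\|E(J)\|$ by any function of $K$. The proof of Proposition \ref{zero} does not do this, since the norm of the Borel class grows like $N^3$ and we have no control of $N$. In the proof of Theorem \ref{Ffinite}, volume was used only to obtain a bounded number of hyperbolic blocks from finitely many manifolds by Dehn filling. A positive answer to the following would therefore be a natural way to finish.

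\begin{question}
Is every family of rational homology spheres with Property F finite?
\end{question}

\begin{thebibliography}{DLVW}
\small
\bibitem[Ag]{Ag} I. Agol, Ribbon concordance of knots is a partial ordering, Commun. Amer. Math. Soc. 2 (2022).
\bibitem[AGM]{AGM} I. Agol, The virtual Haken conjecture, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).
\bibitem[AL]{AL} I. Agol and Y. Liu, Presentation length and Simon's conjecture, J. Amer. Math. Soc. 25 (2012).
\bibitem[AR]{AR} I. Agol and Q. Ren, Ribbon concordance of fibered knots and compressions of surface homeomorphisms, arXiv:2603.10884.
\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-Manifold Groups}, EMS, 2015.
\bibitem[BHS]{BHS} J. Baldwin, J. Hanselman and S. Sivek, Ribbon concordance and fibered predecessors, II: the general case, arXiv:2602.21109.
\bibitem[BS]{BS} J. Baldwin and S. Sivek, Ribbon concordance and fibered predecessors, preprint, 2025.
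\bibitem[BBRW]{BBRW} M. Boileau, S. Boyer, A. W. Reid and S. Wang, Simon's conjecture for 2-bridge knots, Comm. Anal. Geom. 18 (2010).
\bibitem[BP]{BP} M. Boileau and J. Porti, Geometrization of 3-orbifolds of cyclic type, Ast\'erisque 272 (2001).
\bibitem[BBI]{BBI} M. Bucher, M. Burger and A. Iozzi, The bounded Borel class and 3-manifold groups, Duke Math. J. 167 (2018).
\bibitem[CS]{CS} M. Culler and P. Shalen, Varieties of group representations and splittings of 3-manifolds, Ann. of Math. 117 (1983).
\bibitem[DLVW]{DLVW} A. Daemi, T. Lidman, D. S. Vela-Vick and C.-M. M. Wong, Ribbon homology cobordisms, Adv. Math. 408 (2022).
\bibitem[Du]{Du} W. Dunbar, Geometric orbifolds, Rev. Mat. Univ. Complut. Madrid 1 (1988).
\bibitem[Ei]{Ei} E. Einstein, Hierarchies for relatively hyperbolic virtually special groups, arXiv:1903.12284.
\bibitem[GR]{GR} M. Gerstenhaber and O. Rothaus, The solution of sets of equations in groups, Proc. Nat. Acad. Sci. USA 48 (1962).
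\bibitem[Go]{Go} C. McA. Gordon, Ribbon concordance of knots in the 3-sphere, Math. Ann. 257 (1981).
\bibitem[GL]{GL} C. McA. Gordon and J. Luecke, Knots are determined by their complements, J. Amer. Math. Soc. 2 (1989).
\bibitem[GM]{GM} D. Groves and J. Manning, Quasiconvexity and Dehn filling, Amer. J. Math. 143 (2021).
\bibitem[He]{He} J. Hempel, Residual finiteness for 3-manifolds, in Ann. of Math. Stud. 111, 1987.
\bibitem[KK]{KK} P. Kirk and E. Klassen, Chern--Simons invariants of 3-manifolds and representation spaces of knot groups, Math. Ann. 287 (1990).
\bibitem[Os]{Os} D. Osin, Peripheral fillings of relatively hyperbolic groups, Invent. Math. 167 (2007).
\bibitem[Sc]{Sc} P. Scott, Subgroups of surface groups are almost geometric, J. London Math. Soc. 17 (1978).
\bibitem[So]{So} T. Soma, Non-zero degree maps to hyperbolic 3-manifolds, J. Differential Geom. 49 (1998).
\bibitem[Su]{Su} H. Sun, Virtual domination of 3-manifolds II, J. London Math. Soc. 108 (2023).
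\bibitem[Th]{Th} W. Thurston, \emph{The Geometry and Topology of Three-Manifolds}, Princeton lecture notes, 1979.
\bibitem[Wi]{Wi} D. Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Ann. of Math. Stud. 209, 2021.
\bibitem[Zi]{Zi} B. Zimmermann, Finite group actions on Haken 3-manifolds, Quart. J. Math. Oxford 37 (1986).
\end{thebibliography}

\end{document}
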